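\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\setm}{\smallsetminus}
\newcommand{\seg}[1]{\overline{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The Distortion of Tame and Wild Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Denne and Sullivan showed that a nontrivial tame knot has distortion at least $5\pi/3\approx5.24$. We raise this bound to $6.53$ and remove the tameness hypothesis. We also prove that the closed curves of distortion at most $7.5$ are all tame, that they represent only finitely many knot types, and that each of these types contains a curve of least distortion. Numerical examples put the trefoil, at $7.16$, inside this range.
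\end{abstract}

The distortion $\delta$ of a curve is the supremum of the ratio between distance along the curve and distance in space. Among closed curves the round circle has the least distortion, $\pi/2$. Gromov~\cite{Gro} asked whether a single bound suffices to build every knot type, and Pardon~\cite{Par} showed that it does not. Further lower bounds for complicated knots appear in~\cite{GG,BCTT,Vas}.

These results do not say how much distortion is needed to tie any knot at all. For tame knots, Bereznyak and Svetlov~\cite{BS} obtained $\delta>4.76$, and Denne and Sullivan~\cite{DS} obtained $\delta\ge5\pi/3$, which to our knowledge is still the best bound. In the other direction, Mullikin's computations~\cite{Mul}, as reported in~\cite{DS}, give a trefoil with $\delta<7.16$.

We prove that \emph{every nontrivial knot, tame or wild, has $\delta>6.53$} (Corollary~\ref{cor:main}). This closes two thirds of the gap.

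Wild knots are handled by a second bound: \emph{every knot with $\delta\le7.5$ is tame} (Theorem~\ref{thm:tame}). The proof is uniform enough to show that \emph{only finitely many knot types occur with $\delta\le7.5$, and each has a distortion minimizer} (Theorem~\ref{thm:min}). Both tameness and finiteness fail for $\delta<10.7$, by the connected sums of trefoils in~\cite{DS}. Given Mullikin's example, our results confirm the expectation in~\cite{DS} that wild knots need more distortion than the best tame ones. They also settle, for the trefoil, the existence problem for minimizers, which Pardon~\cite{Par} lists as open for every nontrivial knot type.

Our method grows out of~\cite{DS}. Essential secants come from Kuperberg~\cite{Kup} and Denne, Diao and Sullivan~\cite{DDS}. The idea of following an extremal essential arc around a point of the knot is from~\cite{DS}, and logarithmic spirals were used in~\cite{BS} and in the first version of~\cite{DS}. We make two changes. First, we choose the extremal secant by weighing chord length against arclength, so that the secants it produces are long in arclength as well. Second, we define essential secants relative to a neighborhood of the knot. Very short secants are then inessential even on a wild knot, and the absence of essential secants gives a stability property of the knot complement, of the kind studied by Brin and Thickstun~\cite{BT}. From this we deduce tameness.

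We do not determine the least distortion of a nontrivial knot, nor prove that a trefoil achieves it. The constant $6.53$ is close to the limit of an argument that follows one arc around one point, and a sharp bound would presumably have to treat several arcs together.

\section{Definitions and background}

A \emph{knot} is any simple closed curve $K\subset\R^3$. It is \emph{tame} if a homeomorphism of $\R^3$ takes it to a polygon, and \emph{wild} otherwise. We may assume that $K$ has finite length $L$, since otherwise its distortion is infinite. With $d(p,q)$ the length of the shorter arc between $p,q\in K$, the \emph{distortion} is
\[
\delta(K):=\sup_{p\ne q} \frac{d(p,q)}{|p-q|}.
\]
We write $N_\eps$ for the open $\eps$-neighborhood of $K$, with $N_\infty=\R^3$. Since $L<\infty$, almost every translate of a given segment misses $K$. Thus paths can be pushed off $K$, and removing $K$ does not disconnect a connected open set.

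\begin{definition}
Fix $0<\eps<R\le\infty$. A path in $N_R\setm K$ with both ends in $N_\eps$ is \emph{peripheral} if it is homotopic in $N_R\setm K$, with fixed ends, to a path in $N_\eps\setm K$.

A \emph{secant} is a segment $\seg{pq}$ with $p,q\in K$ and $0\le|p-q|<R$. Let $T_\tau(pq)$ be its open $\tau$-neighborhood. The secant is \emph{inessential} if, for some $0<\tau<\min(\eps,R/2)$, every path in $T_\tau(pq)\setm K$ from the ball $B_\tau(p)$ to the ball $B_\tau(q)$ is peripheral. Otherwise it is \emph{essential}. An essential secant that is a limit of inessential ones is \emph{borderline}.
\end{definition}

If two of the paths $\alpha$, $\beta$, $\alpha\beta$ are peripheral, so is the third. Hence, for $\tau$ as in the definition, all paths in $T_\tau(pq)\setm K$ with ends in $B_\tau(p)\cup B_\tau(q)$ are peripheral. Any smaller $\tau$ works as well, and $\tau/2$ works for nearby secants. So being essential is a closed condition. Secants shorter than $\eps$ are inessential.

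The next statement is the analog, for our definition, of \cite[Thm.~7.1]{DDS}.

\begin{proposition}\label{prop:witness}
The interior of a borderline secant $\seg{pq}$ contains a point $x\in K$ such that $\seg{px}$ and $\seg{xq}$ are both essential. We call $x$ a \emph{witness} for $\seg{pq}$.
\end{proposition}

\begin{proof}
First note that if $x\in K\cap\seg{pq}$ and both $\seg{px}$ and $\seg{xq}$ are inessential, then so is $\seg{pq}$. Indeed, $T_\tau(pq)$ is the union of $T_\tau(px)$ and $T_\tau(xq)$, which meet in $B_\tau(x)$. So any path to be tested splits into finitely many peripheral ones.

Suppose now that $\seg{pq}$ is borderline and has no witness. Then $Z:=K\cap\seg{pq}$ is covered by the relatively open sets
\[
Z_1:=\{x:\seg{px}\text{ inessential}\}\ni p,\qquad Z_2:=\{x:\seg{xq}\text{ inessential}\}\ni q.
\]
They are disjoint by the first paragraph, hence compact. Let $x_1$ be the last point of $Z_1$ and let $x_2\in Z_2$ be the next point of $Z$. By the first paragraph again, we get a contradiction if $\seg{x_1x_2}$ is inessential.

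Choose $\tau<|x_1-x_2|$ that works for $\seg{px_1}$ and $\seg{x_2q}$, and put $B_i:=B_\tau(x_i)$. Trim $\tau/2$ from each end of $\seg{x_1x_2}$. For small $\tau'$, the $\tau'$-neighborhood $M$ of the trimmed segment misses $K$, and $T_{\tau'}(x_1x_2)\subset B_1\cup M\cup B_2$.

Slightly translating an inessential secant near $\seg{pq}$ gives a peripheral segment, as close to $\seg{pq}$ as we like. Cut it at a point of $M\cap B_1$ and a point of $M\cap B_2$. The two outer parts are peripheral, so the middle part, which lies in $M$, is too. Since $M$ and $M\cap B_i$ are convex, every path in $M$ with ends in $B_1\cup B_2$ is then peripheral. Any path in $T_{\tau'}(x_1x_2)\setm K$ from $B_1$ to $B_2$ is made of such paths and of paths in $B_1\cup B_2\subset N_\eps$. Thus $\seg{x_1x_2}$ is inessential.
\end{proof}

\begin{lemma}\label{lem:image}
Let $2\rho\le R$, and suppose that for all small $\eps$ every secant shorter than $2\rho$ is inessential. Then for each connected neighborhood $W\subset N_\rho$ of $K$, the groups $\pi_1(W\setm K)$ and $\pi_1(N_\rho\setm K)$ have the same image in $\pi_1(N_R\setm K)$.
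\end{lemma}

\begin{proof}
Take $\eps$ with $N_\eps\subset W$. We must show that each loop $z(t)$ in $N_\rho\setm K$, based in $N_\eps$, is peripheral. For $z\in N_\rho\setm K$, the open ball $B^z$ about $z$ of radius $\operatorname{dist}(z,K)$ lies in $N_R\setm K$. A \emph{descent} from $z$ is a segment that heads toward a nearest point of $K$ and stops somewhere in $N_\eps\setm K$.

Two descents from $z$, toward $p$ and $p'$, can be prolonged within $N_\eps$. They then form a path homotopic in $B^z$ to a segment arbitrarily close to $\seg{pp'}$. As $|p-p'|<2\rho$, this path is peripheral. If $z'$ is close to $z$, any nearest point to $z'$ is close to some nearest point $p$ to $z$. So suitable descents from $z$ and $z'$ lie in $B^z$ and end in the convex set $B^z\cap B_\eps(p)$. Together with $\seg{zz'}$ they too form a peripheral path.

Hence the truth of the statement ``$z|_{[0,t]}$ followed by a descent is peripheral'' is independent of the descent and locally constant in $t$. A descent from a point of $N_\eps$ stays in $N_\eps$. So the statement holds at $t=0$, and at $t=1$ it gives the claim.
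\end{proof}

For a rectifiable path $\gamma$ missing the origin, let $\Theta(\gamma)$ be the length of its radial projection to the unit sphere. It is at least the angle between the endpoints. With $r=|\gamma|$ and arclength $t$, we have $d\Theta=\sqrt{1-\dot r^2}\,dt/r$. Unrolling the cone over $\gamma$ into the plane gives the following.

\begin{lemma}\label{lem:sine}
If $\gamma$ has an endpoint at distance $r$ from $\0$ and $\Theta(\gamma)\ge\omega$, where $0\le\omega\le\pi/2$, then $\gamma$ has length at least $r\sin\omega$.\qed
\end{lemma}

A distortion bound $D$ keeps a curve outside a logarithmic spiral. Throughout we set
\[
\Lambda:=\sqrt{D^2-1},\qquad \eta:=0.0007.
\]

\begin{lemma}\label{lem:spiral}
Let $D\ge6.53$ and $0<t_0\le t_1$. If $\gamma\colon[t_0,t_1]\to\R^3$ has unit speed and $|\gamma(t)|\ge t/D$, then $\Theta(\gamma)\le\Lambda\log(t_1/t_0)+\eta$.
\end{lemma}

\begin{proof}
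Put $\tau:=\log(t/t_0)$ and $z:=t/(Dr)\in(0,1]$, so that $dt/r=Dz\,d\tau$ and $z\,dr/r=z\,d\tau-dz$. For any $B\ge0$, Cauchy--Schwarz gives $\sqrt{1-\dot r^2}\le\sqrt{1+B^2}-Bz\dot r$. Thus
\[
d\Theta\le f(B)\,z\,d\tau+B\,dz,\qquad f(B):=D\sqrt{1+B^2}-B.
\]
The function $f$ has minimum $\Lambda$ at $B=1/\Lambda$, and $f''\le D$. Take $B(\tau):=\min(\Lambda\tau,1/\Lambda)$ and integrate by parts. Since $B(0)=0$ and $f(B)-B'\ge0$, we may then replace $z$ by $1$. We obtain
\[
\Theta\le\int f(B)\,d\tau\le\Lambda\log\frac{t_1}{t_0}+\frac{D}{6\Lambda^4},
\]
and the last term is less than $\eta$.
\end{proof}

\section{Short secants}\label{sec:short}

In this section $D=7.5$, so $\Lambda=7.4330\ldots$, and we write
\[
E(t):=\exp\frac{t+\eta-2\pi}{\Lambda}.
\]
Assume that $\delta(K)\le D$ and $R\le L/3$. We will show that no secant of length at most $R/100$ is essential, so suppose that one is.

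Define $F(p,q):=d(p,q)+\frac52|p-q|$, and note that $F(p,q)\le10|p-q|$. The essential secants with $F\le R/10$ form a nonempty compact set. Let $\seg{ab}$ minimize $F$ among them, and rescale so that $F(a,b)=10$. Then $R\ge100$, $L\ge300$, and every essential secant satisfies
\begin{equation}\label{eq:F}
F(p,q)\ge10,\qquad |p-q|\ge1.
\end{equation}
Let $\gamma$ be the shorter arc from $a$ to $b$, with length $\ell$, and put $s:=|a-b|$. From $\ell+\frac52s=10$ and $s\ge1$ we get $\ell\le7.5$ and $\ell+s\le8.5$.

All witnesses below lie in the convex hull of $\gamma$, hence within arclength $57$ of $a$. The points of $K$ within that arclength form an arc shorter than $L/2$, along which $d$ is additive. We order this arc so that $a<b$.

For $a\le p\le q\le b$, the triangle inequality gives $d(p,q)+|p-q|\le\ell+s$. Hence
\begin{equation}\label{eq:sub}
|p-q|\le4.25,\qquad F(p,q)<20.
\end{equation}
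If $\seg{pq}$ is borderline, a witness $x$ with $p<x<q$ would give $F(p,q)=F(p,x)+F(x,q)\ge20$. So every witness is either \emph{early} ($x<p$) or \emph{late} ($x>q$).

\begin{lemma}\label{lem:both}
No borderline secant $\seg{pq}$ with $a\le p<q\le b$ has both an early witness $x$ and a late witness $y$.
\end{lemma}

\begin{proof}
Put $u:=d(x,p)$, $w:=d(p,q)$, $v:=d(q,y)$ and $T:=u+w+v=d(x,y)$.

Suppose the order on the segment is $p,x,y,q$. By \eqref{eq:F},
\[
|p-x|+\frac uD=\frac{F(x,p)}D+\frac23|p-x|\ge2,
\]
and likewise $|y-q|+v/D\ge2$. As $|x-y|\ge T/D$, we get $|p-q|\ge4+w/D\ge4+|p-q|/D$. This contradicts \eqref{eq:sub}.

So the order is $p,y,x,q$. (Quadrisecants of this type are the ones counted in~\cite{BCSS}.) Rescale so that $T=1$. Seen from $y$, the arc from $p$ back to $x$ turns through an angle at least $\pi$, while $d(y,\cdot)$ grows from $1-u$ to $1$. Lemma~\ref{lem:spiral} gives $1-u\le E(\pi)<0.656$. Thus $u>0.344$, by symmetry $v>0.344$, and so $w<0.312$. Next,
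\[
|p-q|=|p-y|+|y-x|+|x-q|\ge\frac{(w+v)+1+(u+w)}D=\frac{2+w}D.
\]
The arc from $p$ to $q$ crosses the plane through $y$ normal to $\seg{pq}$, at distance at least $v/D$ from $y$. Hence $w^2\ge|p-q|^2+(2v/D)^2$, which gives
\[
55.25\,w^2-4w\ge4+4v^2>4.47.
\]
But the left side is below $4.14$ for $0\le w\le0.312$.
\end{proof}

\begin{lemma}\label{lem:early}
No borderline secant $\seg{ac}$ with $c\in\gamma$ has an early witness. Symmetrically, no borderline secant $\seg{cb}$ with $c\in\gamma$ has a late witness.
\end{lemma}

\begin{proof}
Suppose the origin is an early witness for $\seg{ac}$. Put $u:=d(\0,a)$, $r:=|a|$ and $\phi:=\angle a\0b$. For this proof rescale so that $u+\ell=1$. Then $\gamma$ is parametrized by $t=d(\0,\cdot)\in[u,1]$, with $|\gamma(t)|\ge t/D$. The inequality $F(\0,a)\ge F(a,b)$ becomes
\begin{equation}\label{eq:H}
2u+\tfrac52(r-s)\ge1.
\end{equation}
Since $\0$ lies between $a$ and $c$, we have $|a-c|>r$ and $\Theta(\gamma)\ge2\pi-\phi$.

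\emph{Case 1: $s\le\frac58r$.} Consider the loop $\gamma\cup\seg{ba}$, based at $a$. Remove an initial part of length $0.91r$ and a final part of length $\frac58r$. Neither part reaches $c$, and what remains is the subarc of $\gamma$ with $u+0.91r\le t\le1+s-\frac58r$. Lemmas~\ref{lem:sine} and~\ref{lem:spiral} give
\[
2\pi\le\arcsin0.91+\arcsin\tfrac58+\eta+\Lambda\log\frac{1+s-\frac58r}{u+0.91r}.
\]
Since $E(\arcsin0.91+\arcsin\frac58)<0.549$, it follows that
\[
u+1.25r\le0.549(1+s).
\]
With \eqref{eq:H} this gives $1+2.5s\le1.098(1+s)$, so $s<0.07$. With $r\ge1.6s$ it gives $7.5s\ge\ell=1-u\ge0.451+1.451s$, so $s>0.074$. This is a contradiction.

\emph{Case 2: $s>\frac58r$.} Apply Lemma~\ref{lem:sine} to the initial part of $\gamma$ of length $r\sin\omega$, and Lemma~\ref{lem:spiral} to the rest. We get
\begin{equation}\label{eq:I}
u+r\sin\omega\le E(\phi+\omega)\qquad(0\le\omega<\pi/2).
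\end{equation}
If $\phi\le0.6$, the left side of \eqref{eq:H} is at most
\[
2\big(u+\tfrac{15}{32}r\big)\le2E\big(0.6+\arcsin\tfrac{15}{32}\big)<0.995.
\]
For larger $\phi$, take $\nu\in\{0,\pi/3\}$ with $\pi/2\le\phi+\nu\le\pi$. Project $a-b$ onto a unit vector making angles $\nu$ with $a$ and $\phi+\nu$ with $b$. Since $|b|\ge1/D$, this gives $s\ge r\cos\nu-\cos(\phi+\nu)/D$. Now use \eqref{eq:I} with $\sin\omega=\frac54(1-\cos\nu)$. The left side of \eqref{eq:H} is at most
\[
G_\nu(\phi):=2E(\phi+\omega)+\tfrac13\cos(\phi+\nu),
\]
which is convex in $\phi$ on the stated range. We compute
\[
G_{\pi/3}(0.6)<0.995,\quad G_{\pi/3}(\tfrac{2\pi}3)<0.92,\quad G_0(\tfrac{2\pi}3)<0.98,\quad G_0(\pi)<0.98.
\]
So \eqref{eq:H} fails for every $\phi\in[0,\pi]$.
\end{proof}

\begin{theorem}\label{thm:short}
If $\delta(K)\le7.5$ and $0<\eps<R\le L/3$, then every secant of length at most $R/100$ is inessential. In particular, Lemma~\ref{lem:image} applies with $\rho=R/200$.
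\end{theorem}

\begin{proof}
Otherwise we are in the situation above. In the triangle $\{a\le p\le q\le b\}$, let $X$ and $Y$ be the sets of borderline secants with an early witness and with a late witness. They are closed, because essential secants form a closed set and have length at least $1$. They are disjoint by Lemma~\ref{lem:both}, and they miss the diagonal.

By Lemma~\ref{lem:early}, $X$ misses the side $p=a$ and $Y$ misses the side $q=b$. So neither set separates $(a,a)$ from $(a,b)$. In a disk, if neither of two disjoint closed sets separates two given points, then their union does not (the Phragm\'en--Brouwer property \cite[Ch.~II]{Wil}). Hence some path from $(a,a)$ to $(a,b)$ misses $X\cup Y$. But the first essential secant on that path is borderline, a contradiction.
\end{proof}

\section{Tameness and minimizers}

Throughout this section $\delta(K)\le7.5$. We use standard results on $3$-manifolds from~\cite{Hem}, and the following theorem of Boyd and Wright~\cite{BW}.

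\begin{quote}
A simple closed curve $K\subset\R^3$ is tame if its complement is \emph{$1$-alg} at each $w\in K$. This means that each sufficiently small open set $U\ni w$ contains an open set $V\ni w$ such that every loop in $V\setm K$ that is null-homologous in $U\setm K$ is null-homotopic in $U\setm K$.
\end{quote}

Fix an open neighborhood $U_0$ of $K$ with a retraction $f\colon U_0\to K$. A \emph{torus neighborhood} of $K$ is a compact connected polyhedral $3$-manifold $W\subset U_0$ that contains $K$ in its interior and is bounded by a single torus.

\begin{lemma}\label{lem:tori}
$K$ has arbitrarily small torus neighborhoods.
\end{lemma}

\begin{proof}
Take $R$ small and $\rho=R/200$. Let $H$ be the image of $\pi_1(N_\rho\setm K)$ in $\pi_1(N_R\setm K)$, with base point very near $K$. Start with any compact connected polyhedral manifold neighborhood $W\subset N_\rho$.

If a component of $\partial W$ is not $\pi_1$-injective in $N_R\setm K$, the loop theorem gives a compressing disk for $\partial W$ there. If the disk lies outside $W$, add a thickened copy of it to $W$. If it lies inside, cut along it and keep the piece containing $K$. Neither step enlarges the image of $\pi_1(W\setm K)$, and each lowers the sum of the squared genera of $\partial W$. So we arrive at a neighborhood $W\subset N_R$ for which $\pi_1(W\setm K)$ injects into $\pi_1(N_R\setm K)$, with image contained in $H$.

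For small $\eps$ the group $\pi_1(N_\eps\setm K)$ has image $H$, by Theorem~\ref{thm:short}. It therefore maps onto $\pi_1(W\setm K)$. Since loops can be pushed off $K$, the map $\pi_1(N_\eps)\to\pi_1(W)$ is onto as well. For small $\eps$ this map factors through $\pi_1(K)$, by the straight-line homotopy to $f$. Thus $\pi_1(W)$ is cyclic, and $\partial W$ has total genus at most $1$.

Now add to $W$ its bounded complementary components. Since $\R^3\setm K$ is connected, the result lies in any prescribed neighborhood of $K$ once $R$ is small. Its boundary is connected. It retracts onto $K$, so it is not a ball, and its boundary is a torus.
\end{proof}

Define $\iota\colon\pi_1(U_0\setm K)\to\Z^2$ by sending a loop to its degree under $f$ and its linking number with $K$.

\begin{proposition}\label{prop:abelian}
For every sufficiently small torus neighborhood $W$, the map $\iota$ is injective on $\pi_1(W\setm K)$. In particular this group is abelian.
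\end{proposition}

\begin{proof}
For any torus neighborhood, Mayer--Vietoris and Alexander duality give
\[
H_1(\partial W)\cong H_1(W)\oplus H_1(S^3\setm\operatorname{int}W)\cong\Z\oplus\Z.
\]
Since $f$ maps $H_1(W)$ onto $H_1(K)$, the class of $K$ generates $H_1(W)$. Linking with $K$ is then an isomorphism on the second summand. So $\iota$ is an isomorphism on $\pi_1(\partial W)$. It follows that $\partial W$ is $\pi_1$-injective in $U_0\setm K$, and hence so is $W\setm K$.

Choose $R\le L/3$ with $N_R\subset U_0$. Let $W\subset N_{R/200}$ and $W'\subset\operatorname{int}W$ be torus neighborhoods. By Theorem~\ref{thm:short} and the injectivity just proved, $\pi_1(W'\setm K)$ maps onto
\[
\pi_1(W\setm K)=\pi_1(W\setm\operatorname{int}W')*_{\pi_1(\partial W')}\pi_1(W'\setm K).
\]
The two factors of an amalgam intersect in the amalgamated subgroup, so $\pi_1(W\setm\operatorname{int}W')=\pi_1(\partial W')$. Thus $\iota$ is injective on this group. By Lemma~\ref{lem:tori}, every loop in $W\setm K$ lies in some such $W\setm\operatorname{int}W'$.
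\end{proof}

\begin{theorem}\label{thm:tame}
Every knot with $\delta\le7.5$ is tame.
\end{theorem}

\begin{proof}
Let $w\in K$ and let $U\ni w$ be open. The arclength parametrization of $K$ has a unit derivative almost everywhere. Choose two such points, bounding an arc $A\subset U$ with $w$ in its interior. Small normal disks $\Delta_1,\Delta_2\subset U$ at these points meet $K$ only at their centers, where $K$ crosses from one side to the other. For small $\eps$ the disks separate $A$ from the rest of $K$ within $N_\eps$, and the component of $N_\eps\setm(\Delta_1\cup\Delta_2)$ containing $w$ lies in $U$.

Take $W\subset N_\eps$ as in Proposition~\ref{prop:abelian}. Let $V\subset W$ be a ball about $w$, inside that component, with $f(V)\ne K$. A loop in $V\setm K$ that is null-homologous in $U\setm K$ has $\iota=0$, so it bounds a singular disk in $W\setm K$.

Make this disk transverse to the $\Delta_i$. Each outermost circle of intersection maps to a loop in some $\Delta_i\setm K$. That loop has linking number zero with $K$, so it contracts in the punctured disk $\Delta_i\setm K$. Using these contractions inside the outermost circles gives a null-homotopy in $U\setm K$. So the complement of $K$ is $1$-alg at $w$, and the Boyd--Wright theorem applies.
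\end{proof}

\begin{remark}
The proof uses the distortion bound only for pairs of points within a fixed multiple of $R$ of each other. So a rectifiable knot is tame as soon as $d(p,q)\le7.5|p-q|$ for all sufficiently close $p,q$. In~\cite{BGRM} this question was left open with the constant $2\pi/\sqrt{27}\approx1.21$ in place of $7.5$.
\end{remark}

\begin{theorem}\label{thm:min}
Only finitely many knot types contain a curve with $\delta\le7.5$, and each of them contains a curve of least distortion.
\end{theorem}

\begin{proof}
Let $K_n$ be knots through the origin with length $1$ and $\delta(K_n)\le7.5$. A subsequence of their arclength parametrizations converges uniformly. The limit $K$ is embedded, by the distortion bound, and $\delta(K)\le\liminf\delta(K_n)$ along the subsequence (compare~\cite{KS}). So $K$ is tame. Both claims follow if $K_n$ has the knot type of $K$ for large $n$ in the subsequence.

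Choose a tubular neighborhood $T'$ of $K$, then $R\le1/3$ with $N_{2R}(K)\subset T'$, then a concentric tube $T\subset N_{R/400}(K)$. For large $n$ the knot $K_n$ is homotopic to $K$ in the interior of $T$, and
\[
T\subset N_{R/200}(K_n)\subset N_R(K_n)\subset T'.
\]
By Theorem~\ref{thm:short} and Proposition~\ref{prop:abelian}, applied to $K_n$, the image of $\pi_1(T\setm K_n)$ in $\pi_1(N_R(K_n)\setm K_n)$ is abelian. But $\pi_1(T\setm K_n)\to\pi_1(T'\setm K_n)$ is an isomorphism, so $\pi_1(T\setm K_n)$ is itself abelian.

The exterior of the tame knot $K_n$ in $T$ is irreducible, and the inclusion of $\partial T$ is an isomorphism on $H_1$, hence on $\pi_1$. By Stallings's product theorem \cite[Ch.~10]{Hem}, this exterior is $\partial T\times[0,1]$. Thus $K_n$, like $K$, is a core of $T$.
\end{proof}

\section{Distortion bounds}

From now on $D=6.53$, so $\Lambda=6.45297\ldots$, and $R=\infty$. Assume that $\delta(K)\le D$ and that, for some $\eps$, there is an essential secant. We will reach a contradiction.

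The right trade-off between chord length and arclength is now given by the nonincreasing function
\[
h(t):=\begin{cases}
2 & \text{if } t\le D-\pi,\\
2\sin\big(\frac\pi6+\frac{D-t}3\big) & \text{if } D-\pi\le t\le D,\\
1 & \text{if } t\ge D.
\end{cases}
\]
Each essential secant determines a unique $\lambda>0$ with $|p-q|=\lambda\,h(d(p,q)/\lambda)$, depending continuously on $(p,q)$. Let $\seg{ab}$ minimize $\lambda$, and rescale so that the minimum is $1$. Then every essential secant satisfies
\begin{equation}\label{eq:h}
|p-q|\ge h(d(p,q))\ge1,
\end{equation}
and the first inequality is an equality for $\seg{ab}$. By Proposition~\ref{prop:witness}, borderline secants have length at least $2$.

Let $\gamma$ be the shorter arc from $a$ to $b$, with length $\ell$. Put $s:=|a-b|=h(\ell)\in[1,2]$ and $\sigma:=2\arcsin(s/2)\ge s$. If $\ell>D$ then $s=1$, against the distortion bound. So $\ell\le D$, and the definition of $h$ gives
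\begin{equation}\label{eq:budget}
\tfrac23\ell+\sigma\le\tfrac23D+\tfrac\pi3,\qquad \ell+\sigma\le D+\tfrac\pi3<7.6.
\end{equation}
Let $c$ be the first point of $\gamma$ for which $\seg{ac}$ is essential. This secant is borderline, and we take a witness for it as the origin.

Our first goal is to show that $\seg{\0y}$ is essential for all $y\in\gamma$. The argument refines the case analysis in \cite[\S3]{DS}.

Call a path \emph{admissible} about $\0$ if it is a finite concatenation of \emph{outer pieces}, which avoid $B_1(\0)$, and \emph{dives}, which have both ends outside $B_2(\0)$. The \emph{angle} of an outer piece is its $\Theta$, and the angle of a dive is the angle between its ends. The angle of the path is the sum of these. Put $g:=\sqrt3-\pi/3=0.6848\ldots$.

\begin{lemma}\label{lem:adm}
An admissible path with angle $\alpha\ge\pi/3$ and with an end outside $B_2(\0)$ has length at least $\alpha+g$.
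\end{lemma}

\begin{proof}
After merging adjacent outer pieces, every piece has an end outside $B_2(\0)$. A dive of angle $\beta$ has length at least $4\sin(\beta/2)$. By Lemma~\ref{lem:sine}, an outer piece of angle $\beta$ has length at least $2\sin\beta$ if $\beta\le\pi/3$, and at least $\sqrt3+\beta-\pi/3$ otherwise.

So a piece of either kind has length at least $\beta+g$ if $\beta\ge\pi/3$, and at least $3\sqrt3\,\beta/\pi\ge\beta$ if $\beta\le\pi/3$. If some piece has $\beta\ge\pi/3$ we are done. If none does, the total length is at least $3\sqrt3\,\alpha/\pi\ge\alpha+g$.
\end{proof}

\begin{proposition}\label{prop:ess}
The secant $\seg{\0y}$ is essential for every $y\in\gamma$.
\end{proposition}

\begin{proof}
We use three observations.

(i) Let $o\in K$. A subarc of $\gamma$ whose ends make essential secants with $o$ is admissible about $o$. Indeed, the points making inessential secants form open intervals whose ends are borderline, hence outside $B_2(o)$. Only finitely many of these intervals can reach $B_1(o)$, and we take those as the dives.

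(ii) Two points at distance $s$ outside an open unit ball are joined outside it by a path of length at most $\sigma$. To see this, replace the part of the segment inside the ball by a great-circle arc.

(iii) Suppose an admissible loop about $\0$ has $a$, $c$ and a point $y$ with $|y|\ge2$ on its outer pieces. Then its length is at least $2\pi+2g>7.65$. To see this, cut the loop at $y$ and at whichever of $a,c$ makes an angle at least $\pi/2$ with $y$. Lemma~\ref{lem:adm} applies to both halves, and their angles add up to at least $2\pi$.

Suppose the proposition fails. We show that $\ell+\sigma>7.6$, contrary to \eqref{eq:budget}. If $\seg{\0b}$ is essential, then $\gamma$ is admissible and contains a point $y$ with $\seg{\0y}$ borderline. Close up $\gamma$ by (ii) and apply (iii).

Otherwise let $z$ be the last point of $\gamma$ with $\seg{\0z}$ essential. This secant is borderline, so $|z|\ge2$, and $z$ does not precede $c$. Put $\theta:=\angle c\0z$. By (i) and Lemma~\ref{lem:adm}, the arc from $a$ to $z$ has length at least $\pi+\theta+g$. Let $\ell'$ be the length of the arc from $z$ to $b$, and note that $\ell'+s\ge|z-a|$.

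\emph{Case 1: $\theta\ge\pi/2$.} If $\seg{za}$ avoids $B_1(\0)$, use it to close up the arc from $a$ to $z$, and apply (iii). If not, then $\alpha:=\angle z\0a=\pi-\theta$ lies in $(\pi/3,\pi/2]$. For such angles, subject to $|z|\ge2$ and $|a|\ge1$, the distance $|z-a|$ is least when $|z|=2$ and $|a|=1$. Hence
\[
|z-a|\ge\sqrt{5-4\cos\alpha}\ge\alpha+\sqrt5-\pi/2,
\]
where we used that $\sqrt{5-4\cos\alpha}-\alpha$ is nonincreasing. So $\ell+s\ge2\pi+g+\sqrt5-\pi/2>7.63$.

\emph{Case 2: $\theta<\pi/2$.} Let $x$ be a witness for $\seg{\0z}$, so that $|x|\ge1$. Put $m:=|a-x|$ and $\chi:=\angle\0ax$. In the triangle $\0ax$ we have
\[
m\ge2\cos\tfrac\theta2>1,\qquad \chi\ge\sin\chi\ge\frac{\sin\theta}m,\qquad \angle zxa=\pi-\theta+\chi.
\]
Since $m+(\sin\theta)/m$ increases with $m\ge1$, it follows that $m+\chi\ge2\cos\frac\theta2+\sin\frac\theta2\ge2$. So we can move from $a$ straight away from $x$, through a distance at most $\chi$, to a point $a'$ outside $B_2(x)$.

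Now travel along $\gamma$ from $z$ to $b$, then to $a$, then to $a'$. If $\seg{xb}$ is essential, go from $b$ to $a$ outside $B_1(x)$, as in (ii). If it is not, go straight, and regard everything after the last point of $\gamma$ making an essential secant with $x$ as one dive. Either way the path is admissible about $x$ and has length at most $\ell'+\sigma+\chi$. Lemma~\ref{lem:adm} gives $\ell'+\sigma\ge\pi-\theta+g$. Thus $\ell+\sigma\ge2\pi+2g$.
\end{proof}

To estimate the angle swept out by $\gamma$, define
\[
\psi(t):=\begin{cases}
\int_D^t\big(\frac1{h(\tau)}-\frac23\big)\,d\tau & \text{if } t\le D,\\[2pt]
\Lambda\log\frac tD-\frac23(t-D) & \text{if } t\ge D.
\end{cases}
\]

\begin{lemma}\label{lem:psi}
We have $\psi(t)<0.4403$ for $t\ge3$, and
\[
\psi(t)\ge\arcsin\frac1{2h(t)}-\frac\pi6\qquad\text{for }0<t\le2D.
\]
\end{lemma}

\begin{proof}
On $[D,\infty)$ the function $\psi$ is concave, with maximum $\psi(3\Lambda/2)=0.44024\ldots$. On $[3,D]$ it is convex, with $\psi(D)=0$ and
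\[
\psi(3)=\tfrac23(D-3)-\tfrac32\log(2+\sqrt3)-\tfrac12(D-\pi-3)<0.19.
\]
This proves the first claim.

Let $J$ be the left side of the second claim minus the right side. On $[D,2D]$ we have $J=\psi\ge0$, by concavity and $\psi(2D)>0.1$. On $[D-\pi,D]$, write $h=2\sin\alpha$ with $\alpha\in[\pi/6,\pi/2]$. Then $J=0$ at $\alpha=\pi/6$, and
\[
\sin\alpha\,\frac{dJ}{d\alpha}=h-\frac32+\frac12\sqrt{\frac{4-h^2}{4h^2-1}}.
\]
This is clearly nonnegative for $h\ge3/2$. For $h=1+y$ with $0\le y\le1/2$, it is nonnegative because
\[
(4-h^2)-(3-2h)^2(4h^2-1)=2y+y^2(15-16y-16y^2)\ge0.
\]
Finally, for $t\le D-\pi$ we have $J'(t)=-1/6$, so $J(t)\ge J(D-\pi)\ge0$.
\end{proof}

\begin{theorem}\label{thm:none}
If $\delta(K)\le6.53$ and $R=\infty$, then for every $\eps>0$ all secants of $K$ are inessential.
\end{theorem}

\begin{proof}
Otherwise we are in the situation above. By Proposition~\ref{prop:ess} the origin is not on $\gamma$, and with \eqref{eq:h} we get
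\[
|y|\ge\max\big(h(t),t/D\big),\qquad t:=d(\0,y),
\]
for all $y\in\gamma$. Put $u:=d(\0,a)$, $v:=d(\0,b)$ and $\phi:=\angle a\0b$. Along $\gamma$, the quantity $t$ rises at unit rate from $u$ to $P:=(u+v+\ell)/2$ and then falls to $v$. By \eqref{eq:h} each of $u,v,\ell$ is at least $2$, so $P\ge3$. As $\gamma$ passes through $c$, we have
\begin{equation}\label{eq:wrap}
2\pi\le\Theta(\gamma)+\phi.
\end{equation}

We first bound $\phi$. From $s^2\ge4|a||b|\sin^2(\phi/2)$ and the convexity of $\xi\mapsto\arcsin e^\xi$, we get
\[
\phi\le\arcsin\frac s{2|a|}+\arcsin\frac s{2|b|}.
\]
For $r\ge1$, the difference $\arcsin\frac s2-\arcsin\frac s{2r}$ is nondecreasing in $s$. Since $s\ge1$, this gives
\begin{equation}\label{eq:phi}
\phi\le\sigma+\Big(\arcsin\frac1{2h(u)}-\frac\pi6\Big)+\Big(\arcsin\frac1{2h(v)}-\frac\pi6\Big)\le\sigma.
\end{equation}

Suppose that $u>2D$ or $v>2D$. Integrating $d\Theta\le D\,|dt|/t$ and using $\ell\le D$ gives
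\[
\Theta(\gamma)\le D\log\frac{2D}{2D-\ell}\le\ell\log2.
\]
With \eqref{eq:budget} and \eqref{eq:phi} we get $\Theta(\gamma)+\phi<5.6$, contrary to \eqref{eq:wrap}.

So $u,v\le2D$, and Lemma~\ref{lem:psi} turns \eqref{eq:phi} into
\[
\phi\le\sigma+\psi(u)+\psi(v).
\]
On each of the two parts of $\gamma$ where $t$ is monotone, use $d\Theta\le|dt|/h(t)$ while $t\le D$, and Lemma~\ref{lem:spiral} while $t\ge D$. Since $2P-u-v=\ell$, this yields
\[
\Theta(\gamma)\le2\psi(P)-\psi(u)-\psi(v)+\tfrac23\ell+2\eta.
\]
Adding the last two inequalities and using \eqref{eq:budget} and Lemma~\ref{lem:psi}, we find
\[
\Theta(\gamma)+\phi\le2(0.4403+0.0007)+\tfrac23D+\tfrac\pi3<6.2826<2\pi.
\]
This contradicts \eqref{eq:wrap}.
\end{proof}

\begin{corollary}\label{cor:main}
A simple closed curve in $\R^3$ with distortion at most $6.53$ is tame and unknotted. Equivalently, every nontrivial knot, tame or wild, has $\delta>6.53$.
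\end{corollary}

\begin{proof}
The curve $K$ is tame by Theorem~\ref{thm:tame}. By Theorem~\ref{thm:none} and Lemma~\ref{lem:image} with $\rho=R=\infty$, the group $\pi_1(W\setm K)$ maps onto $\pi_1(\R^3\setm K)$ for a tubular neighborhood $W$ of $K$. So the knot group is abelian, and Dehn's lemma shows that $K$ is unknotted.
\end{proof}

\begin{remark}
None of the results above depends on numerical examples. If we add Mullikin's trefoil with $\delta<7.16$, then Theorem~\ref{thm:min} shows that the trefoil has a distortion minimizer. It also shows that the infimum of $\delta$ over all nontrivial knots is attained. That minimum lies strictly between $6.53$ and $7.16$, and every curve attaining it is tame.
\end{remark}

\end{document}
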